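\documentclass[twoside]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Point}[equation]{}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\newtheorem{Example}[equation]{Example}
\def\H{\mathscr H}
\def\O{\mathcal O}
\def\K{\mathcal K}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\bpi{\boldsymbol\pi}
\def\eps{\varepsilon}
\def\Irr{\operatorname{Irr}}
\def\Ind{\operatorname{Ind}}
\def\Res{\operatorname{Res}}

\title[Geodesic bases and Schur elements]
{Geodesic bases and Schur elements for the cyclotomic Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
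We give one formula for the Schur elements of the Hecke algebras of all
complex reflection groups, starting from a basis of straight line
segments which exists over every ring. Along the way we prove the
parabolic freeness and parabolic trace conjectures and the Mackey
formula, and we find integral bases of the centre and the cocentre.
The proofs use neither the classification nor a computer.
\end{abstract}
\maketitle

\section{Introduction}

The Hecke algebra $\H$ of a complex reflection group $W$ is a
deformation of the group algebra of $W$ \cite{AK,BM,BMR}. It has a
canonical trace form $\tau$. The coefficients of the irreducible
characters in $\tau$ are the inverses of the Schur elements, whose
ratios specialise to the generic degrees. For $W=G(r,1,n)$,
Mathas~\cite{Mathas} constructed an orthogonal basis of $\H$ in the
semisimple case and used it to compute the Schur elements, which were
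also found by Geck, Iancu and Malle~\cite{GIM}. He noted that no such
basis was known without semisimplicity, and that Malle's
calculations~\cite{Malle} for the exceptional groups assumed that
$\tau$ exists.

That assumption is the trace conjecture of Brou\'e, Malle and
Michel~\cite{BMM}. Its proof was recently completed by Chavli,
Chlouveraki, Pfeiffer and Psaromiligkos~\cite{CCPP}, by a computer
calculation for each exceptional group. The freeness conjecture
of~\cite{BMR} is also a theorem, again proved case by case; see
\cite[\S2.2]{CCPP}. Much less is known about the finer structure
of~$\H$. It is conjectured that $\H$ is free over every parabolic
subalgebra~\cite{MR}, and that $\tau$ restricts to the canonical trace
of that subalgebra~\cite{BMM}; the known cases are listed in
\cite{CC} and \cite[\S2.3]{CCPP}. The Mackey formula is known for
Coxeter groups and for $G(r,1,n)$, and Kuwabara, Miyachi and
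Wada~\cite{KMW} conjectured it, in its form for category $\mathscr O$,
for all $W$. Integral bases of the centre have been found for Coxeter
groups~\cite{GR} and for eight groups of rank two~\cite{CP}; for the
centre in type $G(r,1,n)$ see~\cite{HMSW}.

In this paper we settle these questions for every $W$, over every
commutative ring, and we compute the Schur elements by a formula which
is the same for all $W$. We first show that the straight segments
joining a point to the points of a generic orbit are a basis of $\H$
(Theorem~\ref{basis}). This gives a direct construction of $\tau$,
together with two bases whose Gram matrix is triangular
(Theorem~\ref{trace}). An orthogonal basis need not exist
(Remark~\ref{noselfdual}). In particular we obtain case--free proofs of
the freeness and trace conjectures, and of the lifting conjecture of
Malle and Michel~\cite{MMi}. We then prove the Mackey formula and both
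parabolic conjectures (Theorems~\ref{mackey} and~\ref{partrace},
Corollaries~\ref{parfree} and~\ref{catO}). Next we show that the
cocentre and the centre are free, with bases indexed by the conjugacy
classes of $W$ (Theorem~\ref{cocentre}). Finally, we write down the
whole character table of $\H$ in terms of the group $W$, and read off
the Schur elements (Theorem~\ref{schur}). The answer is a quotient of
two explicit determinants. We do not deduce from it the factorisations
of the Schur elements that are known case by case.

Our method is to filter $\H$ by the lengths of paths and to shorten
curves, in the manner of Birkhoff. The filtration is modelled on the
Stokes filtration of an irregular connection. Morse theory has been
applied to Hecke algebras before, through vanishing cycles
in~\cite{GVX} and through loop spaces in~\cite{HKTY}. Our class
representatives are built from flags of eigenspaces, an idea which He
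and Nie~\cite{HN} used for Coxeter groups; they are analogues of the
good elements of Geck and Michel~\cite{GM}, and they include the roots
of the full twist of Brou\'e and Michel~\cite{BMi}. The idea of finding
the Schur elements from the vanishing of $\tau$ on braids with known
character values is Malle's~\cite{Malle}.

\section{The cyclotomic Hecke algebras}

Let $V$ be a finite dimensional Hermitian space and let $W\ne1$ be a
finite subgroup of $U(V)$ generated by reflections. The fixed space
$V^W$ may be non--zero; its codimension is the {\sf rank} of $W$. For
each reflecting hyperplane $H$ fix a linear form $\alpha_H$ with kernel
$H$. The pointwise stabiliser $W_H$ is cyclic of order $e_H$, generated
by the element $s_H$ with determinant $\zeta_H=\exp(2\pi i/e_H)$. Let
$X$ be the complement of the hyperplanes. By Steinberg's
theorem~\cite{St} the stabiliser $W_p$ of $p\in V$ is generated by the
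$s_H$ with $p\in H$; these are the {\sf parabolic subgroups}. In
particular, $W$ acts freely on $X$.

All paths are rectifiable, and $[x,y]$ is the straight segment from $x$
to $y$. We identify a path in $X$ with its $W$--translates, that is,
with a path in $X/W$. The product $\gamma\delta$ is $\gamma$ followed
by the translate of $\delta$ which starts where $\gamma$ ends. A path
from $x$ to $wx$ is an element of the braid group $B=\pi_1(X/W,x)$
which {\sf lifts} $w$. A {\sf braid reflection} around $H$ is a loop
conjugate, by some path, to a small circular arc from $z$ to $s_Hz$
along which $\alpha_H$ turns through $2\pi/e_H$; here $z$ is close to a
point of $H$ lying on no other hyperplane.

Let $R$ be a commutative ring with units $u_{H,j}$, for $0\le j<e_H$,
which depend only on $j$ and the orbit of $H$. For $x,y\in X$ let
$\H(x,y)$ be the $R$--module spanned by the homotopy classes of paths
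from $x$ to $Wy$, subject to the relations
$$\gamma\,(\sigma-u_{H,0})\cdots(\sigma-u_{H,e_H-1})\,\delta=0,$$
where $\gamma$ and $\delta$ are paths and $\sigma$ is a braid
reflection around $H$. The {\sf Hecke algebra} is $\H=\H(x,x)$.
Multiplication by a path is an isomorphism between two of the modules
$\H(x,y)$, which we call {\sf transport}. Everything is obtained by
base change from the {\sf generic} case, in which $R$ is the Laurent
polynomial ring $A=\Z[u_{H,j}^{\pm1}]$. The trivial group will occur as
a parabolic subgroup; its Hecke algebra is $R$.

For $\phi\in\R$ let $\rho_\phi$ be the path $s\mapsto e^{i\phi s}x$,
with any starting point $x$, and let $\bpi=\rho_{2\pi}$. As
$\C^\times$ acts on $X$, for any path $\gamma$ we have
\begin{equation}\label{rotate}
\gamma\rho_\phi=\rho_\phi\,(e^{i\phi}\gamma)
 =\big(s\mapsto e^{i\phi s}\gamma(s)\big)
\end{equation}
up to homotopy.

Write $X_p$ and $\H_p(x,y)$ for the objects attached to the action of
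$W_p$ on $V$, with the parameters $u_{H,j}$ for $H\ni p$. A {\sf chart}
at $p$ is an open convex $W_p$--stable neighbourhood $U$ of $p$ which
meets only those hyperplanes that contain $p$. The maps
$v\mapsto p+t(v-p)$, for $0<t\le1$, commute with $W_p$, preserve $X_p$
and $U$, and shrink any compact set into $U$. So the inclusion of
$U\cap X$ in $X_p$ is a bijection on homotopy classes of paths. Braid
reflections for $W_p$ are represented in $U$ by braid reflections for
$W$, so we have the following.

\begin{Point}\label{chart}
If $U$ is a chart at $p$ then there are linear maps
$\H_p(x,y)\to\H(x,y)$, for $x,y\in U\cap X$, which respect products and
send each path in $U\cap X$ to itself.
\end{Point}

The image of $\H_p=\H_p(x,x)$ is the {\sf parabolic subalgebra} of
$W_p$.

We also need the monodromy of the Knizhnik--Zamolodchikov connection.
Take complex variables $k_{H,j}$, indexed like the $u_{H,j}$, and let
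$\O$ be the ring of entire functions of these variables. Embed $A$ in
$\O$ by $u_{H,j}=\zeta_H^j\exp(2\pi ik_{H,j})$, and set
$$a_H=\sum_{j=0}^{e_H-1}k_{H,j}\sum_{v\in W_H}\det(v)^{-j}v\in\O W.$$

\begin{Point}[{\cite[\S4]{BMR}, \cite[Theorem 5.13]{GGOR}}]\label{KZ}
Let $R=A$. For a piecewise smooth path $\gamma$ from $x$ to $wy$ let
$Y$ be the solution of
$$Y'=Y\sum_Ha_H\frac{\alpha_H(\gamma')}{\alpha_H(\gamma)},
  \qquad Y(0)=1.$$
Then $\kappa(\gamma)=Y(1)w$ defines linear maps
$\kappa:\H(x,y)\to\O W$ which respect products.
\end{Point}

Note that $\kappa(\gamma)=w$ when $k=0$.

Let $a\mapsto a^\vee$ be the automorphism of $A$ which inverts every
$u_{H,j}$. A linear form $\tau$ on the generic algebra is a
{\sf canonical trace} if $\tau(h_1h_2)$ is a symmetric bilinear form
with invertible Gram determinant, if $\tau$ becomes the coefficient of
$1$ in $\C W$ when $u_{H,j}=\zeta_H^j$, and if
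\begin{equation}\label{duality}
\tau(b\bpi)=\tau(b^{-1})^\vee\,\tau(\bpi)\qquad\text{for all }b\in B.
\end{equation}
When $\H$ is free of rank $|W|$ there is at most one canonical trace
\cite[2.1]{BMM}. For $G(r,1,n)$ the form used in~\cite{Mathas} is the
canonical trace; see \cite[\S2.2]{CCPP}.

\section{A geodesic basis for $\H$}

Let $S$ be the unit sphere in $V$. The {\sf length} $\ell(\gamma)$ of a
path in $X$ is the length of its radial projection to $S$. Rescaling by
positive real numbers affects nothing below, so we replace points and
paths by their projections whenever this is convenient. Let
$\angle(x,y)\in[0,\pi]$ be the distance between the projections of $x$
and $y$. This is the length of $[x,y]$, if the segment avoids $0$.

\begin{Definition}
A pair $(x,y)$ in $X$ is {\sf generic} if $[x,wy]\subset X$ for all
$w\in W$. In this case let $T_w(x,y)\in\H(x,y)$ be the class of
$[x,wy]$. For any $x,y\in X$ and $0<r\le\infty$, let $F_r(x,y)$ be the
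submodule of $\H(x,y)$ spanned by the paths of length less than $r$.
\end{Definition}

Thus $(x,y)$ is generic when none of the ratios
$\alpha_H(wy)/\alpha_H(x)$ is a negative real number. For fixed $x$
this holds for a dense open set of $y$.

Say that $W$ has the {\sf straightening property} if, for all generic
$(x,y)$ and all $r$, the module $F_r(x,y)$ is spanned by the $T_w(x,y)$
with $\angle(x,wy)<r$. We prove by induction on $|W|$ that this always
holds. The inductive hypothesis is used in the following form. A
{\sf cap} at $p\in S$ is an open ball in $S$, with centre $p$ and
radius less than $\pi/2$, which meets only hyperplanes through $p$.

\begin{Lemma}\label{local}
Let $\Omega$ be a cap at $p$, and suppose that $W_p$ is trivial or has
the straightening property. Let $\delta$ be a path in $\Omega\cap X$
from $y$ to $z$, and let $\eps>0$. Then $\delta$ is a linear
combination, in $\H(y,z)$, of paths $\delta'$ in $\Omega\cap X$ from
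$y$ to points $wz$, where $w\in W_p$ and
$$\ell(\delta')\le\eps+\min\{\ell(\delta),\angle(y,wz)\}.$$
\end{Lemma}

\begin{proof}
The cone over $\Omega$ is a chart at $p$. If $W_p=1$ then $\delta$ is
homotopic to $[y,z]$. Otherwise choose $z'$ close to $z$ so that
$(y,z')$ is generic for $W_p$ and $\angle(z,z')<\eps/2$. In
$\H_p(y,z')$ the path $\delta[z,z']$ is a combination of segments
$[y,wz']$ with $\angle(y,wz')\le\ell(\delta)+\eps/2$. These segments
lie in the chart, so the same relation holds in $\H(y,z')$
by~(\ref{chart}). Take $\delta'=[y,wz'][wz',wz]$.
\end{proof}

In the next two lemmas we assume that every proper parabolic subgroup
of $W$ is trivial or has the straightening property. The induction
gives no information at the points of $V^W$, so we first treat paths
which are too short to reach them. Let $D(x,y)$ be the minimum of $\pi$
and the numbers $\angle(x,q)+\angle(q,y)$, for $q\in S\cap V^W$. Then
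$D$ is continuous and $D(x,wy)=D(x,y)$. By the triangle inequality,
\begin{equation}\label{belowD}
\angle(x,wy)<D(x,y)\qquad\text{if $[x,wy]$ does not meet $V^W$.}
\end{equation}

\begin{Lemma}\label{short}
Suppose that $(x,y)$ is generic and that $r\le D(x,y)$. Then
$F_r(x,y)$ is spanned by the $T_w(x,y)$ with $\angle(x,wy)<r$.
\end{Lemma}

\begin{proof}
Let $M$ be the span of these elements, and call a path from $x$ to $Wy$
{\sf bad} if it is not in $M$. Let $L$ be the infimum of the lengths of
the bad paths and suppose, for a contradiction, that $L<r$. We take all
paths to lie in $S$ and to have constant speed on $[0,1]$. Let $\Gamma$
be the set of uniform limits of sequences of bad paths whose lengths
tend to $L$. By the Arzel\`a--Ascoli theorem $\Gamma$ is a non--empty
compact set of $L$--Lipschitz paths in $S$. So we can choose
$\gamma=\lim\gamma_k\in\Gamma$ and $t\in[0,1]$ with
$\angle(x,\gamma(t))=Lt$, and with $t$ as large as possible. On $[0,t]$
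the path $\gamma$ is a shortest arc.

Suppose that $t<1$; then $L>0$. Let $p=\gamma(t)$. As $L<D(x,y)$ we
have $p\notin V^W$, so Lemma~\ref{local} applies to a cap $\Omega$ at
$p$. Choose a small $\eta>0$, and put $s=t-\eta$ if $t>0$ and $s=0$ if
$t=0$. For large $k$ the restriction of $\gamma_k$ to $[s,t+\eta]$ lies
in $\Omega$, and we apply the Lemma to it with $\eps=1/k$. This writes
$\gamma_k$ as a combination of paths
$$\gamma_k'=\gamma_k|_{[0,s]}\cdot\delta_k'\cdot
   w\gamma_k|_{[t+\eta,1]},\qquad w\in W_p,$$
at least one of which is bad. Choose such a path for each $k$, and pass
to a subsequence on which $w$ is constant and $\gamma_k'$ converges.
Since $L\le\ell(\gamma'_k)\le\ell(\gamma_k)+1/k$, the limit $\gamma'$
belongs to $\Gamma$, the length of $\delta_k'$ tends to $L(t+\eta-s)$,
and $\gamma'(t+\eta)=w\gamma(t+\eta)$. The other bound in the Lemma
gives
$$\angle\big(\gamma(s),w\gamma(t+\eta)\big)\ge L(t+\eta-s).$$
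On the other hand $\angle(\gamma(s),p)=L(t-s)$ and, because $w$ fixes
$p$, we have $\angle(p,w\gamma(t+\eta))\le L\eta$. So equality holds
throughout, and $p$ lies on the shortest arc from $\gamma(s)$ to
$w\gamma(t+\eta)$. This arc prolongs $\gamma|_{[0,t]}$ to a great
circle arc of length $L(t+\eta)<\pi$. Hence
$\angle(x,\gamma'(t+\eta))=L(t+\eta)$, contrary to the choice of $t$.

Therefore $t=1$, and $\gamma$ is the shortest arc from $x$ to some
$wy$, with $\angle(x,wy)=L<r$. This arc lies in $X$, so for large $k$
it is homotopic in $X$ to $\gamma_k$. Then $\gamma_k=T_w(x,y)\in M$,
which is the desired contradiction.
\end{proof}

\begin{Lemma}\label{span}
If $(x,y)$ is generic then the $T_w(x,y)$ span $\H(x,y)$.
\end{Lemma}

\begin{proof}
Suppose first that $W$ has rank one, with hyperplane $H$. A path from
$x$ to $Wy$ is determined up to homotopy by the change in
$\arg\alpha_H$, which runs over a coset of $(2\pi/e_H)\Z$. The segments
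are the $e_H$ classes for which this change lies in $(-\pi,\pi)$. They
have the form $T,T\sigma,\dots,T\sigma^{e_H-1}$, so they span by the
defining relation, whose constant term is a unit.

Now let $W$ have rank $n\ge2$. Fix $x$, and write $N(y)$ for the span
of the $T_w(x,y)$. Let $X'$ be the open set of those $y\in X$ for which
no segment $[x,wy]$ meets $V^W$; it contains every generic $y$. By
(\ref{belowD}) and continuity, each point of $X'$ has a convex
neighbourhood in which
$\angle(x,wy_1)+\angle(y_1,y_2)<D(x,y_2)$ for all $y_1$, $y_2$ and $w$.
For generic $y_1$ and $y_2$ in this neighbourhood, Lemma~\ref{short}
gives $N(y_1)[y_1,y_2]\subseteq N(y_2)$, and equality follows by
symmetry. Subdividing, we see that $N(y)\gamma=N(y')$ for every path
$\gamma$ in $X'$ between generic points $y$ and $y'$.

The set $X\setminus X'$ lies in the union of the real subspaces
$V^W+\R wx$, which have real codimension $2n-1\ge3$. So every path in
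$X$ from $y$ to $wy$ is homotopic to a path in $X'$. As $N(wy)=N(y)$,
it follows that $N(y)$ is a right $\H(y,y)$--submodule. It contains a
path, so it is all of $\H(x,y)$.
\end{proof}

\begin{Theorem}\label{basis}
Let $R$ be any commutative ring and let $(x,y)$ be generic. Then
$\{T_w(x,y)\mid w\in W\}$ is a basis of $\H(x,y)$. For every $r$, the
elements with $\angle(x,wy)<r$ are a basis of $F_r(x,y)$.
\end{Theorem}

\begin{proof}
The straightening property follows by induction on $|W|$, from
Lemma~\ref{short} if $r\le D(x,y)$, and from Lemma~\ref{span} and
(\ref{belowD}) if $r>D(x,y)$. For linear independence we may take
$R=A$. The elements $\kappa(T_w(x,y))$ are linearly independent over
$\O$, because at $k=0$ they are the elements of $W$.
\end{proof}

The segments change when $(x,y)$ crosses a wall, but the filtration
does not.

\begin{Corollary}\label{constant}
Let $x,y\in X$ and suppose that $r$ is none of the numbers
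$\angle(x,wy)$. If $(x',y',r')$ is close enough to $(x,y,r)$ then
$$F_r(x,y)=[x,x']\,F_{r'}(x',y')\,[y',y].$$
\end{Corollary}

\begin{proof}
Choose $\eta>0$ with $|\angle(x,wy)-r|>4\eta$ for all $w$. Take a
convex neighbourhood of $(x,y)$ in $X\times X$ in which any two pairs
are joined by segments of total length less than $\eta$, and identify
the corresponding modules by transport. Fix a generic pair $(x'',y'')$
in it. If $|r'-r|<\eta$ then
$$F_{r-2\eta}(x'',y'')\subseteq F_{r'}(x',y')
  \subseteq F_{r+2\eta}(x'',y'').$$
The outer terms are equal by Theorem~\ref{basis}. So the middle term
does not depend on $(x',y',r')$.
\end{proof}

\section{The trace form}

Of the angles $\angle(x,-wx)$ exactly one, namely that with $w=1$, is
equal to $\pi$. So the short paths from $x$ to $-Wx$ should span a
submodule of corank one, and this will be the kernel of $\tau$. For
$x\in X$ define
$$K_x=F_\pi(x,-x)\,\rho_\pi\subseteq\H(x,x).$$
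Choose $r$ with $\max_{w\ne1}\angle(x,-wx)<r<\pi$. By
Corollary~\ref{constant}, $F_r(x,-x)$ does not depend on this choice,
so it equals $F_\pi(x,-x)$. Together with Theorem~\ref{basis}, the
Corollary now gives the following.

\begin{Point}\label{top}
If $(x,y)$ is generic and $y$ is close enough to $-x$ then the elements
$T_w(x,y)[y,-x]\rho_\pi$ are a basis of $\H(x,x)$, and those with
$w\ne1$ are a basis of~$K_x$.
\end{Point}

The pair $(x,e^{i\phi}x)$ is generic for all but finitely many $\phi$
modulo $2\pi$. Take $\phi$ slightly larger than $-\pi$ and put
$y=e^{i\phi}x$. The basis in~(\ref{top}) becomes
$$b_w=T_w(x,e^{i\phi}x)\,\rho_{-\phi}\qquad(w\in W).$$
Each $b_w$ is a braid which lifts $w$. Moreover $b_1=1$, since
$[x,e^{i\phi}x]$ is homotopic to $\rho_\phi$ in $\C^\times x$. Hence
$\H(x,x)=R\oplus K_x$.

\begin{Definition}
Let $\tau:\H(x,x)\to R$ be the linear form with $\tau(1)=1$ and kernel
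$K_x$. Equivalently, $\tau(b_w)=\delta_{w1}$.
\end{Definition}

To describe the Gram matrix, fix $y\in X$ such that none of the ratios
$\alpha_H(wy)/\alpha_H(x)$ is real and the angles $\angle(x,wy)$ are
distinct. Almost every $y$ will do. Set
$$P_w=[x,wy]\in\H(x,y)\qquad\text{and}\qquad
  Q_w=[wy,-x]\,\rho_\pi\in\H(y,x).$$
The pairs $(x,y)$ and $(y,-x)$ are generic, so $\{P_w\}$ and $\{Q_w\}$
are bases. If $\gamma$ is a path from $x$ to $y$ then
$\{P_w\gamma^{-1}\}$ and $\{\gamma Q_w\}$ are bases of $\H$.

\begin{Theorem}\label{trace}
Let $R$ be any commutative ring.
\begin{enumerate}
\item The form $\tau$ is invariant under conjugation by paths. In
particular, $\tau(h_1h_2)=\tau(h_2h_1)$ for all $h_1,h_2\in\H$.
\item If $\angle(x,vy)<\angle(x,wy)$ then $\tau(P_vQ_w)=0$, and
$\tau(P_wQ_w)$ is a unit for all $w$. Hence $\H$ is a symmetric
algebra.
\item If $R=A$ then $\tau$ is the canonical trace, and
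$\tau(b_w)=\tau(b_w^{-1}\bpi)=0$ for all $w\ne1$.
\end{enumerate}
\end{Theorem}

\begin{proof}
If $x'$ is close to $x$ then $K_x=[x,x']K_{x'}[x',x]$, by
Corollary~\ref{constant} and~(\ref{rotate}). Also $K_{wx}=K_x$.
Subdividing, we see that conjugation by any path preserves these
submodules. It also preserves $1$, so (i) follows.

The path $P_vQ_w\rho_{-\pi}$ is homotopic to a product of two segments,
of total length $\angle(x,vy)+\pi-\angle(x,wy)$. If this is less than
$\pi$ then $P_vQ_w\in K_x$. Now let $v=w$ and $z=wy$. The punctured
half plane $(\R x+\R_{\ge0}z)\setminus\{0\}$ is simply connected, and
it lies in $X$ by the choice of $y$. So $[x,z][z,-x]$ is homotopic to
$[x,y'][y',-x]$, where $y'=-x+\eps z$. The pair $(x,y')$ is generic for
all but finitely many $\eps>0$, since the imaginary part of each ratio
$\alpha_H(w'y')/\alpha_H(x)$ is a non--constant affine function of
$\eps$. Taking $\eps$ small, (\ref{top}) shows that
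$P_wQ_w=T_1(x,y')[y',-x]\rho_\pi$ generates $\H/K_x\cong R$. This
proves (ii).

Let $R=A$. Since $b_w$ lifts $w$, the form $\tau$ specialises to the
coefficient of $1$ in $\C W$. Let $\iota$ be the anti--automorphism of
$\H$ which inverts every braid and every $u_{H,j}$. If $\gamma$ is a
path from $x$ to $-Wx$ of length less than $\pi$ then,
by~(\ref{rotate}),
$$\iota(\gamma\rho_\pi)\,\bpi=\rho_{-\pi}\gamma^{-1}\rho_{2\pi}
  =(-\gamma^{-1})\,\rho_\pi\in K_x.$$
Here $-\gamma^{-1}$ is the image of the reversed path under $-1\in U(V)$.
So $h\mapsto\tau(\iota(h)\bpi)$ vanishes on $K_x$, and therefore
$\tau(\iota(h)\bpi)=\tau(h)^\vee\tau(\bpi)$ for all $h$. Taking
$h=b^{-1}$ gives~(\ref{duality}), and taking $h=b_w$ gives the last
assertion. Taking $h=\bpi$ shows that $\tau(\bpi)$ is a unit.
\end{proof}

Inverting the triangular matrix in (ii) gives a pair of dual bases of
$\H$, with no assumption on $R$ or on the parameters. Part (iii) says
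that $\{b_w\}$ is a {\sf good section} in the sense of~\cite{MMi}; in
particular, the lifting conjecture \cite[Conjecture~2.6]{MMi} holds.

\begin{Remark}\label{noselfdual}
The orthogonal basis of \cite[\S3]{Mathas} has no analogue over $A$ in
general. Let $W=G(3,1,1)$, so that $\H$ is commutative and
$\{b_w\}=\{1,\sigma,\sigma^2\}$. We claim that no basis of $\H$ has a
Gram matrix with only one non--zero entry in each row. We have
$\tau(1)=1$, $\tau(\sigma^2)=0$ and $\tau(\sigma^4)=f$, where
$f=(u_0+u_1+u_2)u_0u_1u_2$. Modulo $2$ the map $h\mapsto\tau(h^2)$ is
additive, so its image is the module $I$ generated by $1$ and $f$ over
$\mathbb F_2[u_0^{\pm2},u_1^{\pm2},u_2^{\pm2}]$. If such a basis
existed then its diagonal Gram entries would be zero or units, so $I$
would be spanned by monomials. However, $I$ contains $f$ and does not
contain its term $u_0^2u_1u_2$.
\end{Remark}

\section{Parabolic subalgebras}

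Fix $a,b\in V$, charts $U_a$ and $U_b$ at these points, and
$x\in U_a\cap X$ and $y\in U_b\cap X$. Then $\H(x,y)$, which is a copy
of $\H$, is a bimodule for $\H_a=\H_a(x,x)$ and $\H_b=\H_b(y,y)$. For
$d\in W$ let $W^{(d)}=W_a\cap dW_bd^{-1}$ and let $\H^{(d)}$ be its
Hecke algebra. As $W^{(d)}$ is parabolic in $W_a$, and $d^{-1}W^{(d)}d$
is parabolic in $W_b$, (\ref{chart}) gives homomorphisms from
$\H^{(d)}$ to $\H_a$ and to $\H_b$. They are well defined up to inner
automorphisms.

\begin{Theorem}[The Mackey formula]\label{mackey}
Over any commutative ring there is an isomorphism of
$(\H_a,\H_b)$--bimodules
$$\H(x,y)\cong\bigoplus_{d\in W_a\backslash W/W_b}
   \H_a\otimes_{\H^{(d)}}\H_b.$$
\end{Theorem}

\begin{proof}
Multiplying $b$, $U_b$ and $y$ by $e^{i\phi}$ does not change the
bimodule, by~(\ref{rotate}). So we may assume that
$\alpha_H(wb)/\alpha_H(a)$ is never a negative real number, when it is
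defined. Then an interior point of $[a,wb]$ lies on $H$ only if both
ends do.

Let $d$ run over a set of double coset representatives. Choose interior
points $a'\in U_a$ and $b'\in dU_b$ of $[a,db]$, near its two ends. The
points within a small distance of $[a',b']$ form a convex open set
$U^{(d)}$. It is a chart at every point of $[a',b']$, and these points
have stabiliser $W^{(d)}$. Further, $U^{(d)}\cap U_a$ is a chart at $a'$
and $U^{(d)}\cap dU_b$ is a chart at $b'$. Choose points $x_d$ and $y_d$
of $X$ in these two smaller charts, and a path $\gamma_d$ from $x_d$ to
$y_d$ in $U^{(d)}\cap X$. Every loop in $(U^{(d)}\cap X)/W^{(d)}$ at
$x_d$ can be deformed into the first smaller chart, and its conjugate
by $\gamma_d$ can be deformed into the second. Therefore
$h\otimes h'\mapsto h\gamma_dh'$ is a well defined bimodule map
$$\H_a(x,x_d)\otimes_{\H^{(d)}}\H_b(d^{-1}y_d,y)
   \longrightarrow\H(x,y).$$
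By transport, its source is isomorphic to
$\H_a\otimes_{\H^{(d)}}\H_b$. Let $\Phi$ be the sum of these maps.

We claim that $\Phi$ is surjective. Moving $x$ and $y$ inside their
charts, we may assume that $(x,y)$ is generic and very close to
$(a,b)$. Let $w=w_1dw_2$, with $w_1\in W_a$ and $w_2\in W_b$. Then
$T_w(x,y)$ is the class of $[w_1^{-1}x,dw_2y]$, which is close to
$[a,db]$. Cut this segment near $a'$ and near $b'$, and join the cut
points to $x_d$ and $y_d$ inside the two smaller charts. This writes it
as a product of a path in $U_a$, a path from $x_d$ to $y_d$ in
$U^{(d)}$, and a path in $dU_b$. The middle factor is homotopic to
$\beta\gamma_d$ for a loop $\beta$ in $U^{(d)}\cap U_a$. So $T_w(x,y)$
is in the image of $\Phi$, and the claim follows from
Theorem~\ref{basis}.

A surjection between free modules of the same finite rank is an
isomorphism. So it remains to show that the source of $\Phi$ is free of
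rank $|W|$ over $R$. If $W_a=1$ or $W_b=1$ this follows from
Theorem~\ref{basis}. This special case shows that every Hecke algebra
is free over each parabolic subalgebra, on either side, with rank equal
to the index. In general, therefore, the summand for $d$ is free over
$R$ of rank $|W_a||W_b|/|W^{(d)}|=|W_adW_b|$, and these ranks add up to
$|W|$.
\end{proof}

We record the special case, which is the parabolic freeness conjecture
of Malle and Rouquier~\cite{MR}.

\begin{Corollary}\label{parfree}
For every $p\in V$ the map $\H_p\to\H$ is injective, and $\H$ is free
of rank $|W:W_p|$ as a left $\H_p$--module and as a right
$\H_p$--module.
\end{Corollary}

Next we prove the parabolic trace conjecture of~\cite{BMM}.

\begin{Theorem}\label{partrace}
The restriction of $\tau$ to $\H_p$ is the trace form $\tau_p$ of
$\H_p$.
\end{Theorem}

\begin{proof}
We may assume that $p\in S$ and $W_p\ne1$. Choose a unit vector $x'$ in
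$p^\perp\cap X_p$. Applying~(\ref{top}) to $W_p$, with
$y=e^{i\phi}x'$, shows that the kernel of $\tau_p$ at $x'$ is spanned
by loops $\delta\rho_\pi$, where $\delta$ is a path in
$p^\perp\cap X_p$ of length $\lambda<\pi$. Take $\delta$ to lie in $S$
and to have constant speed. Transport to the base point $p+\eps x'$
takes $\delta\rho_\pi$ to the loop $p+\eps e^{i\pi s}\delta(s)$, which
lies in a chart at $p$ when $\eps$ is small. By~(\ref{rotate}), the
product of this loop with $\rho_{-\pi}$ in $X$ is the path
$e^{-i\pi s}p+\eps\delta(s)$. Its length is
$$\sqrt{(\pi^2+\eps^2\lambda^2)/(1+\eps^2)}<\pi.$$
So $\tau$ vanishes on the kernel of $\tau_p$, and
$\tau(1)=1=\tau_p(1)$.
\end{proof}

The Mackey formula lifts to category $\mathscr O$ of the rational
Cherednik algebra by an argument of Losev and
Shelley-Abrahamson~\cite{LS}, which is also used in~\cite{KMW}. This
proves \cite[Conjecture~0.1]{KMW}.

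\begin{Corollary}\label{catO}
For any $W$ and any parameters, the Bezrukavnikov--Etingof functors
satisfy
$$\Res^W_{W_a}\circ\Ind^W_{W_b}\cong
 \bigoplus_{d\in W_a\backslash W/W_b}
 \Ind^{W_a}_{W^{(d)}}\circ\,d(-)\circ\Res^{W_b}_{d^{-1}W^{(d)}d}.$$
\end{Corollary}

\begin{proof}
We use the following results of Shan
\cite[Theorem~2.1, Corollary~2.3, Proposition~2.9]{Shan}, whose
hypotheses on the Hecke algebras hold by Theorems~\ref{basis}
and~\ref{trace}. The exact functors $\Res$ and $\Ind$ are biadjoint, so
they preserve projectives; and the KZ functor intertwines them with
restriction and coinduction for the Hecke algebras. Coinduction is
isomorphic to induction, since $\H$ is free over $\H_p$ and both
algebras are symmetric. By transport of structure, KZ also commutes
with twisting by $d$. So, by Theorem~\ref{mackey}, the two sides become
isomorphic after applying KZ. As KZ is fully faithful on projectives
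\cite[Theorem~5.16]{GGOR}, the two sides are isomorphic on projectives.
Being exact, they are isomorphic.
\end{proof}

\section{The centre and the cocentre}

We now shorten closed curves, in order to find a basis of the
{\sf cocentre} $\H/[\H,\H]$. The induction requires a twisted version
of the problem.

Let $g\in U(V)$ normalise $W$ and satisfy $u_{gH,j}=u_{H,j}$. A
{\sf $g$--loop} is a path in $X$ from some $x$ to $hx$, where
$h\in Wg$. Let $C(Wg)$ be the quotient of $\bigoplus_x\H(x,gx)$ by the
relations $\gamma=\delta^{-1}\gamma\,(g\delta)$, for paths $\gamma$ and
$\delta$. Thus $C(Wg)$ is spanned by the $g$--loops, and two of these
are equal if they are $W$--translates or are homotopic through
$g$--loops. In particular $C(W)=\H/[\H,\H]$. We assume that
$$\text{no $h\in Wg$ has both $\lambda$ and $\bar\lambda$ as
eigenvalues, for any $\lambda$.}\leqno(\dag)$$
Then each $h\in Wg$ has eigenvalues $e^{i\theta_1},\dots,e^{i\theta_m}$
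with $0<|\theta_1|<\dots<|\theta_m|<\pi$. Let $E_1,\dots,E_m$ be the
eigenspaces, let $\Theta$ act on $E_j$ as $\theta_j$, and write
$x=\sum x_j$ with $x_j\in E_j$. For each hyperplane let $j(H)$ be the
least $j$ such that $E_j\not\subseteq H$. Call $x$ {\sf steep} for $h$
if
$$|\alpha_H(x_{j(H)})|>\sum_{j>j(H)}|\alpha_H(x_j)|
  \qquad\text{for all }H.$$
If $x$ is steep then $s\mapsto e^{is\Theta}x$ is a $g$--loop in $X$.

The contractions $x\mapsto\sum\eps^jx_j$, for $0<\eps\le1$, preserve
the open set of steep vectors. For small $\eps$ they carry into it any
compact subset of $\{x\mid\alpha_H(x_{j(H)})\ne0\text{ for all }H\}$,
and this last set is connected. So the set of steep vectors is
non--empty and connected. Consequently the class $c_h\in C(Wg)$ of the
loop $e^{is\Theta}x$ does not depend on $x$, and it depends only on the
$W$--conjugacy class of $h$.

\begin{Proposition}\label{twisted}
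Suppose that $(\dag)$ holds. Then the elements $c_h$, for $h\in Wg$,
span $C(Wg)$.
\end{Proposition}

\begin{proof}
We argue by induction on $\dim V$. If the group is trivial then $X=V$
and all $g$--loops are homotopic, so we may assume that $W\ne1$. Let
$M$ be the span of the $c_h$ and suppose that $M\ne C(Wg)$. Call a
$g$--loop bad if it is not in $M$, and let $L$ be the infimum of the
lengths of the bad loops.

By $(\dag)$, none of the functions $\alpha_H(hx)/\alpha_H(x)$ is a real
constant, so $(x,gx)$ is generic for a dense set of $x$. Moving base
points slightly and applying Theorem~\ref{basis}, we find bad segments
$[x_k,hx_k]$ whose lengths tend to $L$. Passing to a subsequence, we
may assume that $h$ is fixed and that the unit vectors $x_k$ converge
to $a\in S$. Then $\angle(a,ha)=L$, and $0<L<\pi$ by $(\dag)$.

We first show that $a$ is an eigenvector of $h$. Let $p=ha$, and let
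$\eta>0$ be less than $L/2$ and less than the radius of a cap at $p$.
Let $\gamma_k$ be the shortest arc from $x_k$ to $hx_k$. Take $y_k$ on
$\gamma_k$ and $z_k$ on $h\gamma_k$, both at distance $\eta$ from
$hx_k$, and let $y$ and $z$ be their limits. By sliding the base point,
$\gamma_k$ is equal in $C(Wg)$ to the arc from $h^{-1}z_k$ to $y_k$
followed by the broken arc from $y_k$ through $hx_k$ to $z_k$. Apply
Lemma~\ref{local} to this broken arc. We obtain bad loops of length at
most
$$\ell(\gamma_k)-2\eta+\angle(y_k,wz_k)+1/k,$$
where $w\in W_p$ may be taken to be constant. So
$\angle(y,wz)\ge2\eta$, which forces $p$ to be the midpoint of the arc
from $y$ to $wz$. Hence $h'=wh$ maps the arc from $a$ to $p$ to its own
prolongation beyond $p$. In other words, $h'$ rotates the real plane
spanned by $a$ and $p$ through the angle $L$, and so
$(h'-e^{iL})(h'-e^{-iL})a=0$. By $(\dag)$ one of these two factors is
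invertible. Therefore $ha=h'a=e^{i\theta}a$, with $|\theta|=L$.

The group $W_a$ acts on $a^\perp$ as a reflection group, and the coset
$W_ah$ satisfies $(\dag)$ there. Let $C'$ be the corresponding module.
By induction it is spanned by elements $c'_{h'}$, for $h'\in W_ah$.
Define $\mu:C'\to C(Wg)$ by sending a loop $\gamma$ to
$$s\longmapsto e^{i\theta s}a+\eps\gamma(s)
  =e^{i\theta s}\big(a+\eps e^{-i\theta s}\gamma(s)\big),$$
for small $\eps>0$. The right hand side is the product of a path in a
chart at $a$ with $\rho_\theta$. So $\mu$ respects the relations, by
(\ref{rotate}) and~(\ref{chart}).

For large $k$ the segment $[x_k,hx_k]$ is in the image of $\mu$. To see
this, divide the segment pointwise by the non--zero scalar
$1-s+se^{i\theta}$. The result is a path from $x_k$ to
$e^{-i\theta}hx_k$ inside a small ball about $a$, and its product with
$\rho_\theta$ is homotopic to the segment. Now deform this path
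linearly to its orthogonal projection on $a+a^\perp$. The deformation
stays in $X$, and it commutes with $e^{-i\theta}h$. So the segment is
homotopic, through $g$--loops, to a loop of the required form.

To reach a contradiction it is now enough to show that
$\mu(c'_{h'})\in M$ for all $h'\in W_ah$. Let $\Theta$, $\theta_j$ and
$E_j$ refer to the action of $h'$ on $V$. Then $\mu(c'_{h'})$ is the
loop $e^{is\Theta}x$, where $x=a+\eps x'$ and $x'\in a^\perp$ is any
vector which is steep for $h'$ with respect to $W_a$. There are two
cases.

Suppose that $\theta=\theta_1$, so that $a\in E_1$. Then $x$ is steep
for small $\eps$. Indeed, if $a\notin H$ then $j(H)=1$ and the term
$\alpha_H(a)$ dominates, while if $a\in H$ the required inequality is
the one satisfied by $x'$. So $\mu(c'_{h'})=c_{h'}\in M$.

Otherwise $|\theta_1|<L$ and $E_1\subseteq a^\perp$. Choose $x'$ with
$x'_1\ne0$ and contract it until $\|\Theta x'\|<L\|x'\|$. Then the loop
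$e^{is\Theta}x$ has length $\|\Theta x\|/\|x\|<L$, so it lies in $M$ by
the definition of $L$.
\end{proof}

We now remove the twist. Let $w\in W$ have distinct eigenvalues
$e^{i\vartheta_1},\dots,e^{i\vartheta_m}$, where $0\le\vartheta_j<2\pi$.
Order them so that $|\vartheta_j-\pi|$ increases, putting the smaller
$\vartheta_j$ first in case of a tie. Define $E_j$, $j(H)$ and steep
vectors as above, using this order. Let $c_w\in\H/[\H,\H]$ be the class
of the loop
$$s\longmapsto\sum_je^{i\vartheta_js}x_j\qquad\text{($x$ steep)}.$$
This is a braid which lifts $w$. Its class depends only on the
conjugacy class $C$ of $w$, so we also write it as $c_C$.

\begin{Theorem}\label{cocentre}
Let $R$ be any commutative ring, and let $C$ run over the conjugacy
classes of $W$.
\begin{enumerate}
\item The cocentre $\H/[\H,\H]$ is free with basis $\{c_C\}$.
\item The centre of $\H$ is free with basis $\{z_C\}$, where $z_C$ is
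determined by $\tau(z_Cc_{C'})=\delta_{CC'}$. It is obtained by base
change from the centre of the generic algebra.
\end{enumerate}
\end{Theorem}

\begin{proof}
Let $g$ be the scalar $e^{i\phi}$, where $\phi=-\pi+\eps$ and $\eps>0$
is small. The angles attached to $gw$ are
$\theta_j=\vartheta_j-\pi+\eps$. So $(\dag)$ holds, and the two
orderings of the eigenspaces agree. By~(\ref{rotate}), multiplication
by $\rho_{-\phi}$ is an isomorphism from $C(Wg)$ to $\H/[\H,\H]$ which
sends $c_{gw}$ to $c_w$. Hence the $c_C$ span, by
Proposition~\ref{twisted}.

The cocentre commutes with base change, so for linear independence we
may take $R=A$. For $\chi\in\Irr(W)$ the map $\chi\circ\kappa$ is a
trace on $\H$. At $k=0$ the matrix $(\chi(\kappa(c_C)))$ is the
character table of $W$, so its determinant is non--zero. This
proves~(i).

By Theorem~\ref{trace}, the map $z\mapsto\tau(z\,\cdot\,)$ identifies
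the centre with the dual of the cocentre, compatibly with base change.
So (ii) follows from (i).
\end{proof}

In particular, over a field the dimension of the centre of $\H$ is the
number of conjugacy classes of $W$, whatever the characteristic and the
parameters.

\section{The Schur elements}

Let $R=A$ and let $\K$ be the field of fractions of $\O$. By the proof
of Theorem~\ref{basis}, $\kappa$ induces an isomorphism from
$\K\otimes_A\H$ to $\K W$. So $\K\otimes_A\H$ is split semisimple, and
its irreducible characters are the $\chi_k=\chi\circ\kappa$, for
$\chi\in\Irr(W)$. As $\tau$ is a non--degenerate trace, there are
unique non--zero $s_\chi\in\K$ such that
$$\tau=\sum_{\chi\in\Irr(W)}\frac1{s_\chi}\,\chi_k.$$
These are the {\sf Schur elements}. We find them by evaluating both
sides on the $c_w$.

For $w\in W$ set
$$Z_w=\sum_H\vartheta_{j(H)}\,a_H\in\O W.$$
So each hyperplane is weighted by the angle of the first eigenspace of
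$w$ which it does not contain.

\begin{Proposition}\label{characters}
Let $w\in W$ and $\chi\in\Irr(W)$. Then
$\chi_k(c_w)=\chi\big(\exp(iZ_w)\,w\big)$.
\end{Proposition}

\begin{proof}
Let $x$ be steep. For every $0<\eps\le1$ the loop
$\gamma_\eps(s)=\sum_j\eps^je^{i\vartheta_js}x_j$ represents $c_w$, so
$\chi(\kappa(\gamma_\eps))$ does not depend on $\eps$. As $\eps\to0$
the quotient $\alpha_H(\gamma_\eps')/\alpha_H(\gamma_\eps)$ tends to
$i\vartheta_{j(H)}$, uniformly in $s$. The differential equation
in~(\ref{KZ}) therefore tends to $Y'=iYZ_w$, and for each value of $k$
the element $\kappa(\gamma_\eps)$ tends to $\exp(iZ_w)w$.
\end{proof}

The exponential is a finite expression. Put $\vartheta_0=0$ and let
$J_j$ be the sum of the $a_H$ over the hyperplanes containing
$E_1+\dots+E_{j-1}$. Then
$$Z_w=\sum_{j=1}^m(\vartheta_j-\vartheta_{j-1})J_j.$$
The element $J_j$ is central in the group algebra of the parabolic
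subgroup which fixes $E_1+\dots+E_{j-1}$ pointwise. These subgroups
form a chain and are normalised by $w$, so the $J_j$ commute with each
other and with $w$. They play the part of the Murphy operators
in~\cite{Mathas}. Their eigenvalues are linear forms in the $k_{H,j}$.
Thus $\chi_k(c_w)$ is a sum, over their joint eigenspaces, of the trace
of $w$ times a monomial in fractional powers of the
$\zeta_H^{-j}u_{H,j}$. By Theorem~\ref{cocentre} every value of
$\chi_k$ is an $A$--linear combination of these, with coefficients
independent of $\chi$.

\begin{Lemma}\label{vanish}
If $w\ne1$ then $\tau(c_w)=0$.
\end{Lemma}

\begin{proof}
By~(\ref{rotate}), the product of the loop defining $c_w$ with
$\rho_{-\pi}$ is the path $\sum_je^{i(\vartheta_j-\pi)s}x_j$. The
square of its length is
$\sum_j(\vartheta_j-\pi)^2\|x_j\|^2/\|x\|^2$. Since $x\in X$ we have
$wx\ne x$, so $x_j\ne0$ for some $j$ with $\vartheta_j\ne0$. Hence the
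length is less than $\pi$, and the loop lies in $K_x$.
\end{proof}

Choose an element $w_C$ in each conjugacy class $C$, and form the
square matrix
$$\Xi=\Big(\chi\big(\exp(iZ_{w_C})\,w_C\big)\Big)_{\chi,C}.$$
Let $\Xi^\chi$ be obtained from $\Xi$ by replacing row $\chi$ with the
row which has $1$ in the column of the identity class and $0$
elsewhere.

\begin{Theorem}\label{schur}
Let $W$ be any complex reflection group. The Schur elements of its
generic Hecke algebra are the unique solution of the equations
$$\sum_{\chi\in\Irr(W)}\frac{\chi\big(\exp(iZ_w)\,w\big)}{s_\chi}
  =\delta_{w1}\qquad(w\in W).$$
Explicitly, $s_\chi=\det\Xi/\det\Xi^\chi$.
\end{Theorem}

\begin{proof}
As $c_1=1$, the equations follow from Proposition~\ref{characters} and
Lemma~\ref{vanish}. At $k=0$ the matrix $\Xi$ is the character table of
$W$, so $\det\Xi\ne0$. Now apply Cramer's rule.
\end{proof}

\begin{Example}
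Let $W=G(r,1,1)$ and $w=s_H^m$, with $0\le m<r$. Then
$Z_w=(2\pi m/r)a_H$, and the equations are
$\sum_ju_j^m/s_j=\delta_{m0}$. So $\Xi$ is a Vandermonde matrix and
$s_j=\prod_{l\ne j}(1-u_j/u_l)$.

Next let $W=\mathfrak S_3$ act on $\C^2$, with $u_0=q$ and $u_1=-1$.
Then $Z_w$ is $\pi\sum a_H$ for a transposition and
$\frac{2\pi}3\sum a_H$ for a $3$--cycle. The rows of $\Xi$ for the
trivial, sign and reflection characters are $(1,q^3,q^2)$, $(1,-1,1)$
and $(2,0,-q)$. The corresponding Schur elements are
$$(1+q)(1+q+q^2),\qquad q^{-3}(1+q)(1+q+q^2),\qquad q^{-1}(1+q+q^2).$$
\end{Example}

The canonical trace is unique, so for $W=G(r,1,n)$ the quotients in
Theorem~\ref{schur} are the products over hooks computed in~\cite{GIM}
and \cite[\S5]{Mathas}. It remains open to find a product formula of
that kind which is valid for all~$W$.

\end{document}
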